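\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\pin}{\psi^{\rm in}}
\newcommand{\pout}{\psi^{\rm out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Flat handlebodies with prescribed boundary data]{Flat handlebodies with prescribed conformal class and mean curvature of the boundary}
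\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Anderson's boundary value problem for flat metrics on a handlebody of positive genus, in which the conformal class and the mean curvature of the boundary are prescribed. Assume that the conformal class is induced by some metric with nonnegative scalar curvature and mean convex boundary. For every positive mean curvature function we prove that the solutions form a compact set, with no assumption on their area, and that their total degree is one. In particular a solution exists. The assumption on the conformal class is necessary, and it always holds on the solid torus. The proof is a neck analysis for a twisted spinorial Yamabe type equation.
\end{abstract}
\maketitle

\section{Introduction}

For a conformally invariant equation, existence is usually approached by understanding how solutions can blow up. Such theories have been built for Liouville type equations \cite{BM}, for the Yamabe equation \cite{Sc,LZ} and for the super-Liouville equation \cite{JWZ,JZZ}. Here we use the blow-up analysis of a nonlinear Dirac equation to solve a boundary value problem from surface theory.

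An elliptic problem for a surface in $\R^3$ can prescribe half of its two fundamental forms. The induced metric is not an elliptic datum. Anderson \cite{An1} showed that the pair $(c,H)$, formed by the conformal class and the mean curvature, is one, and that it is an elliptic boundary condition for Einstein metrics. In \cite{An3} he asked which pairs $(c,H)$ on a closed surface can be realized. On $S^2$ there is an obstruction of Kazdan--Warner type \cite{AHO}, and Anderson uses a degree argument to obtain branched immersions whose mean curvature is $H$ up to an affine function. In positive genus he left open the computation of the degree, on which existence depends.

We consider the positive genus problem in its form for Einstein metrics \cite{An1,An2}. Ricci flat three-manifolds are flat, and a compact orientable flat three-manifold with strictly mean convex boundary is a handlebody \cite{MSY}. So let $N$ be a handlebody of genus $k\ge1$, let $\Sigma=\partial N$, and let $c$ be a conformal class and $H$ a smooth positive function on $\Sigma$. We look for a metric $g$ on $N$ such that
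\begin{equation}\label{bvp}
g\ \text{is flat},\qquad [g|_\Sigma]=c,\qquad H_g=H .
\end{equation}
Here $H_g$ is the average of the principal curvatures for the inner normal. The developing map of a solution restricts to a conformal immersion into $\R^3$ of the boundary of the universal cover $\widetilde N$. This immersion is equivariant under a group of rigid motions. The group is part of the unknown, and need not be trivial.

By the spinor representation of surfaces \cite{Fr}, problem \eqref{bvp} leads to the spinorial Yamabe type equation
\begin{equation}\label{sy}
D\psi=H|\psi|^2\psi ,
\end{equation}
twisted by an unknown flat bundle. Ammann \cite{Am} solved the untwisted equation with constant $H$ under a strict Aubin type inequality. His solutions give periodic immersions, which may be branched and whose periods are not controlled. For variable $H$ on spheres, see \cite{Xu,IX} for existence results and \cite{LT} for blow-up analysis. To our knowledge, neither a global existence theorem nor an area bound has been published for \eqref{bvp} with $k\ge1$.

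Our method comes from the work of Liu and Wei \cite{LW}, who coupled \eqref{sy} to a Liouville equation. They reduce the estimate of the scalar function on a neck to an estimate of the spinor. They control the spinor by absorbing a small potential into the Dirac estimate, and they use the Pohozaev identity, as in \cite{JZZ}, to decide what a limit inside the neck can be. In \eqref{bvp} the scalar function is the conformal factor of the boundary, and we treat it in the same way.

\begin{defn}
A conformal class on $\Sigma$ is \emph{admissible} if it is induced by a metric on $N$ with nonnegative scalar curvature and with $H_g>0$.
\end{defn}

Our first result says that blow-up does not occur.

\begin{thm}\label{thm1}
Let $c_n\to c$ and $H_n\to H$ smoothly, where $c$ is admissible and $H>0$. Let $g_n$ solve \eqref{bvp} with data $(c_n,H_n)$. Then, after pulling back by diffeomorphisms that fix $\Sigma$ pointwise, a subsequence of $g_n$ converges smoothly to a solution with data $(c,H)$.
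\end{thm}

The same estimate holds along a homotopy to a linear problem. This allows us to compute the degree.

\begin{thm}\label{thm2}
Let $c$ be admissible and $H>0$. Then \eqref{bvp} has a smooth solution. More precisely, the boundary metrics of the solutions correspond bijectively to the fixed points of a compact map $\Phi_0$ of a Banach space, defined in Section \ref{s:proofs}. The fixed points form a bounded set, and the Leray--Schauder degree of $I-\Phi_0$ on a large ball is $1$.
\end{thm}

A solution of \eqref{bvp} shows that $c$ is admissible. Hence the solvability question has a complete answer.

\begin{cor}\label{cor}
For a conformal class $c$ on $\Sigma$ the following are equivalent:
\begin{itemize}
\item[(1)] $c$ is admissible;
\item[(2)] $c$ is the conformal class of a boundary of constant mean curvature $1$ of a flat metric on $N$;
\item[(3)] problem \eqref{bvp} is solvable for every smooth $H>0$.
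\end{itemize}
If $N$ is a solid torus, these statements hold for every $c$.
\end{cor}

\begin{rem}
For $k\ge3$ there are classes that are not admissible. A hyperelliptic curve of genus $k$ has an even spin structure with harmonic spinors, and every even spin structure extends over some handlebody. Lemma \ref{HM} excludes the resulting class. Solutions need not be unique: a quotient of a solid unduloid has the same data as a suitable quotient of a solid cylinder. We do not treat the ball, or functions $H$ with zeros.
\end{rem}

Three points distinguish the analysis from that of \cite{LW}.
\begin{itemize}
\item[(1)] No energy bound is available. Its place is taken by an inequality of Hijazi and Montiel \cite{HM}, which says that a weighted Cauchy transform is a contraction. This suffices to classify the bubbles.
\item[(2)] A vanishing neck energy is not enough for us. We use the Pohozaev identity to show that the interaction of a bubble with its surroundings is of lower order than its scale. We then contradict this with a positive mass, following the scheme of Schoen \cite{Sc} and Li--Zhu \cite{LZ}.
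\item[(3)] The mass endomorphism of a spin surface is zero \cite{AHM}. However, the inequality of \cite{HM} holds for all flat bundles on $N$, and in positive genus one of them has nonzero mass at any given point.
\end{itemize}

Section \ref{s:basic} contains the notation and some basic lemmas. Section \ref{s:ground} treats an auxiliary eigenvalue problem. The bubbles are classified in Section \ref{s:bubble}, and the necks are analysed in Section \ref{s:neck}. The theorems are proved in Section \ref{s:proofs}.

\section{Some basic lemmas}\label{s:basic}

In this section we write the boundary of a flat metric as a spinor and collect four lemmas.

Fix an orientation and a spin structure on $N$. For each $c$ they give a square root $K^{1/2}$ of the canonical bundle of $\Sigma$. Fix disjoint meridians $\mu_1,\dots,\mu_k$ whose discs cut $N$ into a ball, and disjoint annuli around them. Let $d\tau_j$ be a closed form supported in the $j$-th annulus, with $\tau_j$ increasing from $0$ to $1$ across it.

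By a \emph{flat bundle} $E$ we mean a flat Hermitian bundle on $N$, restricted to $\Sigma$. Since $\pi_1N$ is free, $E$ is isomorphic to a trivial bundle with connection $d+\sum\xi_jd\tau_j$, where the $\xi_j$ are skew-Hermitian matrices of norm at most $\pi$. Thus the flat bundles of a given rank form a compact family. The letter $V$ denotes one with holonomy in $SU(2)$. On $\C^2$ put
\[
J(a_1,a_2)=(-\bar a_2,\bar a_1),\qquad \omega(a,b)=a_1b_2-a_2b_1 .
\]
Both are $SU(2)$-invariant. Moreover $\omega(a,Jb)=\la a,b\ra$ and $\la Ja,a\ra=0$.

Formulas are written in a holomorphic coordinate $z$ and a parallel unitary frame. A \emph{potential} is a density $U|dz|$ with $U\ge0$, and $\|\chi\|_U^2=\int U|\chi|^2$. For a section $\psi$ of $K^{1/2}\otimes V$, the Dirac equation with potential $U$ reads
\begin{equation}\label{dirac}
2\db\psi=UJ\psi,\qquad\text{or equivalently}\qquad 2\partial(J\psi)=-U\psi .
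\end{equation}
By Carleman's similarity principle, the zeros of a nontrivial solution are isolated.

We recall the spinor representation \cite{Fr}. If $\psi$ solves \eqref{dirac}, then the forms
\begin{equation}\label{weier}
df_\xi=\im\big(\omega(\xi\psi,\psi)\,dz\big),\qquad \xi\in\mathfrak{su}(2),
\end{equation}
are closed. They define an equivariant map $f$ from the universal cover of $\Sigma$ to $\mathfrak{su}(2)^*=\R^3$. Where $\psi\ne0$, it is an immersion with metric $|\psi|^4|dz|^2$ and mean curvature $U/|\psi|^2$. The boundary of a flat metric on $N$ arises in this way, up to an isometry of $\R^3$. In that case $V$ is the dual of the spinor bundle $\mathbb S$ of $N$, and $\psi$ is a constant multiple of the positive part of the identity section of $\mathbb S\otimes V$. We call $(V,\psi)$ the \emph{boundary spinor}.

\begin{lem}\label{HM}
Let $g$ be a metric on $N$ with nonnegative scalar curvature, $H_g>0$ and boundary metric $e^{2u}|dz|^2$. Put $U=H_ge^u$. For every flat bundle $E$ and every section $w$ of $K^{1/2}\otimes E$,
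\begin{equation}\label{hardy}
\int_\Sigma U|w|^2\le\int_\Sigma\frac{4|\db w|^2}{U}.
\end{equation}
If $g$ is flat with boundary spinor $(V,\psi)$, then equality implies that $w=A\psi$ for a parallel homomorphism $A:V\to E$.
\end{lem}

\begin{proof}
This is due to Hijazi and Montiel \cite{HM} for trivial $E$, and their argument is unchanged by a flat twist. Prescribing the positive part of a spinor on $\Sigma$ is an elliptic boundary condition for which the Dirac operator of $N$ is invertible. Let $\Xi$ be the harmonic section of $\mathbb S\otimes E$ with positive part $w$, and let $w_-$ be its negative part. The spinorial Reilly formula gives
\begin{align*}
\int_N\Big(|\nabla\Xi|^2+\frac{\rm scal}4|\Xi|^2\Big)
&=\int_\Sigma\big(2\re\la D_\Sigma w,w_-\ra-H_g|w|^2-H_g|w_-|^2\big)dA\\
&\le\int_\Sigma\big(H_g^{-1}|D_\Sigma w|^2-H_g|w|^2\big)dA .
\end{align*}
In coordinates, the last integral is the difference of the two sides of \eqref{hardy}. If it vanishes, then $\Xi$ is parallel, and so it is a parallel homomorphism from $V=\mathbb S^*$ to $E$.
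\end{proof}

From now on $c$ is admissible. By Lemma \ref{HM}, $\db$ is injective on $K^{1/2}\otimes E$. It has index zero, so it is invertible. For a continuous potential $U$ define
\[
T\chi=(2\db)^{-1}(U\chi).
\]
We call $U$ \emph{contractive} if $\|T\chi\|_U\le\|\chi\|_U$ for all flat bundles $E$ and all $\chi$. The potential in Lemma \ref{HM} is contractive. The operator $U^{1/2}\db^{-1}U^{1/2}$ on $L^2$ depends continuously on $c$ and on $U\in C^0$. So contractivity passes to limits as long as the limiting class is admissible.

Locally we have
\[
T\chi(z)=\frac1{2\pi}\int S_E(z,y)U(y)\chi(y)\,dy ,
\]
where $S_E$ is the Szeg\H o kernel. The difference $S_E(z,y)-(z-y)^{-1}$ is holomorphic and depends continuously on $c$.

\begin{lem}\label{mass}
For a trivial bundle, $S(z,y)=(z-y)^{-1}+O(|z-y|)$. For each $x\in\Sigma$ there are a bundle $V$ and a number $m\ne0$ such that
\[
S_V(z,y)=\frac1{z-y}+\diag(m,-m)+o(1)\qquad\text{as }z,y\to x .
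\]
\end{lem}

\begin{proof}
Take the $\mu_j$ as $a$-cycles. Let $\varpi=(\varpi_1,\dots,\varpi_k)$ be the normalized holomorphic differentials, and let $\Theta$ be the theta function with the characteristic of $K^{1/2}$. For $e\in\R^k$, let $L_e$ be the flat line bundle with multipliers $1$ along $a_j$ and $e^{-2\pi ie_j}$ along $b_j$. It extends over $N$, so $\Theta(e)\neq0$. In particular $\Theta$ is even. By \cite[Chapter II]{Fay},
\[
S_{L_e}(z,y)=\frac{\Theta(e+\int_y^z\varpi)}{\Theta(e)\,\mathsf E(z,y)},
\]
where the prime form satisfies $\mathsf E(z,y)=(z-y)(1+O(|z-y|^2))$. Hence the constant term at $x$ is $m_e=\varpi(x)\cdot\nabla\log\Theta(e)$. It is odd in $e$, which proves the first claim.

The function $\Theta$ is a Fourier series in $e$ with frequencies in a translate of $\mathbb Z^k$, and none of its coefficients is zero. Since $k\ge1$, we have $\varpi(x)\ne0$. So $m_e\ne0$ for some real $e$, and we take $V=L_e\oplus L_{-e}$.
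\end{proof}

The next lemma excludes branch points.

\begin{lem}\label{zeros}
Let $\psi\not\equiv0$ solve \eqref{dirac} on $\Sigma$. Suppose that $U\in C^1$ is contractive and that $U>0$ wherever $\psi\ne0$. Then $\psi$ has no zeros.
\end{lem}

\begin{proof}
The form $q(\chi)=\|\chi\|_U^2-\|T\chi\|_U^2$ is nonnegative. Suppose that on an open set where $U>0$ we have $\chi=b\otimes J\psi$ and $T\chi=b\otimes\psi$, with $b$ holomorphic. If $\zeta$ is smooth and supported in that set, then $T(2\db\zeta/U)=\zeta$. So \eqref{dirac} gives
\begin{equation}\label{polar}
q\Big(\chi,\frac{2\db\zeta}{U}\Big)=\re\int\big(\la\chi,2\db\zeta\ra-U\la T\chi,\zeta\ra\big)=-2\re\int\la\partial b\otimes J\psi,\zeta\ra .
\end{equation}

Assume that $\psi(x_0)=0$, and move the annuli off the zeros of $\psi$. Let $\Omega$ be a meromorphic differential with a double pole at $x_0$, no other pole, and no periods along the $\mu_j$. Then $\Omega=dB+\sum\beta_jd\tau_j$ for some $\beta_j\in\C$ and some single-valued function $B$ with a simple pole at $x_0$. For small $t$, let $E_t$ be the flat bundle with
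\[
\xi_j=t\begin{pmatrix}0&-\bar\beta_j\\ \beta_j&0\end{pmatrix},
\]
and let $b_t=(1,tB)$. Then $\nabla b_t=\big(-t^2B\sum\bar\beta_jd\tau_j,\ t\Omega\big)$. So away from $x_0$, $\db b_t$ is $O(t^2)$ and is supported in the annuli.

The section $b_t\otimes\psi$ of $K^{1/2}\otimes E_t\otimes V$ is bounded, so its singularity at $x_0$ is removable. Hence it equals $T\chi_t$, where
\[
\chi_t=b_t\otimes J\psi+2U^{-1}\db b_t\otimes\psi .
\]
Since $\la J\psi,\psi\ra=0$, we get $q(\chi_t)=4\int|\db b_t|^2|\psi|^2/U=O(t^4)$.

Fix $\zeta$ with support away from the annuli and the zeros. By the Cauchy--Schwarz inequality, the left side of \eqref{polar} is $O(t^2)$. But $\partial b_t=(0,t\Omega)$ there, so for suitable $\zeta$ the right side is a nonzero multiple of $t$. This is a contradiction.
\end{proof}

A flat metric on $N$ is pulled back from $\R^3$ by an equivariant local diffeomorphism of $\widetilde N$. This map can be replaced by any $C^1$-close equivariant map with the same boundary values. So a flat metric can always be taken as regular as its boundary data allow.

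\begin{lem}\label{fill}
Let $g_n$ be flat metrics on $N$ whose boundary metrics and shape operators converge in $C^5$ to $(\gamma,A)$. Suppose that $\gamma$ is positive definite and $\operatorname{tr}A>0$. Then $(\gamma,A)$ are the boundary data of a flat metric on $N$. If the convergence is smooth, then a subsequence of $g_n$ converges smoothly to such a metric, after pulling back by diffeomorphisms that fix $\Sigma$.
\end{lem}

\begin{proof}
Let $\kappa$ bound the principal curvatures. We first recall why the inner normal exponential map embeds $\Sigma\times[0,1/\kappa)$; compare \cite{Ho}. Otherwise, at the first distance where injectivity fails, two sheets of the parallel surface touch with opposite normals and without crossing. The sum of their mean curvatures is then nonpositive. This is impossible, since in flat space the mean curvature increases along inner parallel surfaces.

On these collars the metrics $g_n=dt^2+\gamma_n((1-tA_n)\cdot,(1-tA_n)\cdot)$ converge. Every point lies within distance $1/\min H_{g_n}$ of $\Sigma$. Attach outer collars with convergent metrics that are products near their ends, and take the doubles. These closed manifolds have bounded curvature and diameter, and their volumes are bounded below. So a subsequence has a Cheeger--Gromov limit.

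The embeddings of the collars converge by the Arzel\`a--Ascoli theorem. After small isotopies, the comparison diffeomorphisms therefore respect the collars. The part of the limit corresponding to $N$ is flat, has boundary data $(\gamma,A)$, and is diffeomorphic to $N$ relative to $\Sigma$.
\end{proof}

\section{Ground states and flat metrics}\label{s:ground}

In this section we prepare the fixed point formulation of \eqref{bvp}. For a positive potential $U\in C^{5,1/2}$ put
\begin{equation}\label{ray}
\lambda(U)^2=\min_{V}\ \min_{w\ne0}\ \frac{\int4|\db w|^2/U}{\int U|w|^2},
\end{equation}
where $w$ is a section of $K^{1/2}\otimes V$. The number $\lambda(U)$ is positive, homogeneous of degree $-1$, and strictly decreasing in $U$.

The operator $-2U^{-1}J\db$ is self-adjoint for the real scalar product of $L^2(U)$, and it anticommutes with $i$. So the minimum in \eqref{ray} is attained by a pair $(V,\psi)$ with
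\[
2\db\psi=\lambda(U)UJ\psi,\qquad\psi\not\equiv0 .
\]
We call such a pair a \emph{ground state}. Let $c_n\to c$ smoothly and $U_n\to U$ in $C^{5,1/4}$. Then $\lambda(U_n)\to\lambda(U)$. By elliptic estimates and the compactness of the family of bundles, normalized ground states subconverge in $C^6$ to a ground state.

\begin{prop}\label{ground}
Let $c$ be admissible and $U>0$. There is a flat metric on $N$ with boundary class $c$ and with $H_ge^u=\lambda(U)U$. Its boundary spinor is the only ground state, up to $SU(2)$-isomorphisms and positive factors. In particular, ground states have no zeros and $\lambda(U)U$ is contractive.
\end{prop}

\begin{proof}
Call $(c,U)$ \emph{good} if there is a flat metric with boundary class $c$ for which $H_ge^u$ is a positive constant multiple of $U$.

\medskip\noindent\textbf{Step 1.} The proposition holds for good pairs.

We may assume that $U=H_ge^u$. Let $(V,\psi)$ be the boundary spinor. Lemma \ref{HM} shows that $\lambda(U)=1$, that $U$ is contractive, and that any ground state $(V',\psi')$ has the form $\psi'=A\psi$ with $A$ parallel. Comparing the two equations gives $(AJ-JA)\psi=0$. In a parallel frame the values of $\psi$ span $\C^2$, because $\db\psi$ is a nonzero multiple of $J\psi$. So $A$ commutes with $J$, and it is a positive multiple of an $SU(2)$-isomorphism.

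\medskip\noindent\textbf{Step 2.} For every ground state, the periods of \eqref{weier} along the $\mu_j$ vanish.

Let $\xi$ be a parallel section of $\mathfrak{su}(V)$ over the $j$-th annulus. Adding $t\xi\,d\tau_j$ to the connection gives another flat bundle. The derivative at $t=0$ of the numerator in \eqref{ray}, with $w=\psi$, is
\[
8\re\int\frac{\db\tau_j\,\la\xi\psi,\db\psi\ra}{U}=-4\lambda\re\int\db\tau_j\,\omega(\xi\psi,\psi)=-2\lambda\int d\tau_j\wedge df_\xi .
\]
It vanishes by minimality, and the last integral is $\pm\int_{\mu_j}df_\xi$. Consequently $f$ is defined on $\partial\widetilde N$, and it is equivariant under a representation $\varrho$ of $\pi_1N$ by rigid motions.

\medskip\noindent\textbf{Step 3.} The set of good pairs is open.

Let $(c_n,U_n)$ converge to a good pair, whose flat metric has developing map $F$. By Step 1, ground states of $(c_n,U_n)$ subconverge to the boundary spinor of that metric. By Step 2 they give conformal immersions $f_n$ of $\partial\widetilde N$. After rigid motions we have $f_n\to F|_{\partial\widetilde N}$ locally in $C^2$, and $\varrho_n\to\varrho$.

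We use the Ehresmann--Thurston argument. Choose $\vartheta\in C_c^\infty(\widetilde N)$ whose translates by $\pi_1N$ add up to $1$, and put
\[
F_n(x)=\sum_{\sigma\in\pi_1N}\vartheta(\sigma^{-1}x)\,\varrho_n(\sigma)F(\sigma^{-1}x).
\]
This map is $\varrho_n$-equivariant and converges to $F$. The difference $f_n-F_n|_{\partial\widetilde N}$ is a $C^1$-small section of a flat vector bundle over $\Sigma$. Extend it to a small section over $N$ and add it to $F_n$. For large $n$ the result is an equivariant local diffeomorphism with boundary values $f_n$. So $(c_n,U_n)$ is good.

\medskip\noindent\textbf{Step 4.} The set of good pairs is closed among the pairs with admissible class.

Let good pairs $(c_n,U_n)$ converge to $(c,U)$. By Step 1 and continuity, $\lambda(U)U$ is contractive. The normalized boundary spinors subconverge to a ground state, which has no zeros by Lemma \ref{zeros}. So the boundary data of the suitably scaled flat metrics converge, and Lemma \ref{fill} shows that $(c,U)$ is good.

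\medskip\noindent\textbf{Step 5.} Conclusion.

A metric as in the definition of admissibility can be given positive scalar curvature. Indeed, multiply it by $(1+t\phi)^4$, where $-\Delta\phi=1$, $\phi|_\Sigma=0$ and $t>0$ is small. This keeps the boundary metric and the condition $H_g>0$.

Carlotto and Li \cite{CL} proved that on a compact connected orientable three-manifold, the space of metrics with positive scalar curvature and strictly mean convex boundary, if nonempty, is path-connected modulo diffeomorphisms. The handlebody $N$ embeds in $\R^3$ with strictly mean convex boundary \cite{LM}. Hence $c$ is joined, through admissible classes, to the boundary class of a flat metric on $N$ with $H_g>0$. Steps 3 and 4, applied along a path of pairs, show that $(c,U)$ is good.
\end{proof}

\section{The equation of a bubble}\label{s:bubble}

In this section we classify the entire solutions that arise by rescaling. Finite energy is not assumed. Let
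\[
\cC\phi(z)=\frac1{2\pi}\int_\C\frac{\phi(y)}{z-y}\,dy,\qquad \Psi_h(z)=\sqrt{\frac2h}\ \frac{(1,\bar z)}{1+|z|^2}\quad(h>0).
\]
Then $2\db\,\cC\phi=\phi$ and $2\db\Psi_h=h|\Psi_h|^2J\Psi_h$. By \emph{rescaling} we mean replacing $\psi$ and $U$ by $\rho^{1/2}\psi(\rho z)$ and $\rho U(\rho z)$.

\begin{prop}\label{bubble}
Let $\psi\not\equiv0$ be a smooth solution of \eqref{dirac} on $\C$ with $U=h|\psi|^2$. Assume that
\begin{itemize}
\item[(a)] $\|\cC(U\chi)\|_U\le\|\chi\|_U$ for all $\chi\in C_c(\C,\C^2)$;
\item[(b)] $|x-y|\min\{|\psi(x)|^2,|\psi(y)|^2\}\le\Lambda$ whenever $|x-y|\le\frac12$, for some constant $\Lambda$.
\end{itemize}
Then $\psi=\Psi_h$ up to a translation, a rescaling and an element of $SU(2)$.
\end{prop}

\begin{proof}
Apply (a) to some $\chi$ with $\int U\chi\ne0$. This gives
\begin{equation}\label{growth}
\int_\C\frac{U}{1+|z|^2}<\infty .
\end{equation}

\noindent\textbf{Step 1.} The Hopf differential $Q=\omega(\psi,\partial\psi)$ vanishes.

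From \eqref{dirac} we get $\partial|\psi|^2=\la\partial\psi,\psi\ra$ and
\[
2\db Q=|\psi|^2\partial U-U\partial|\psi|^2=0 .
\]
Fix $z_0$, and let $x_0$ be a maximum point of $|\psi|$ on $\overline B_{1/4}(z_0)$. By (b), $|\psi(y)|^2\le\Lambda/|y-x_0|$ on this disc. One of the two circles about $z_0$ of radii $\frac1{16}$ and $\frac3{16}$ has distance at least $\frac1{16}$ from $x_0$. By elliptic estimates, $|\psi|+|\nabla\psi|\le C$ on the $\frac1{64}$-neighbourhood of that circle, with $C$ independent of $z_0$.

By the maximum principle $Q$ is bounded, hence constant. If $Q\ne0$, then $|\psi|$ is bounded below on each of these neighbourhoods. This contradicts \eqref{growth}.

\medskip\noindent\textbf{Step 2.} If $b$ is holomorphic on $\{\psi\ne0\}$ and $|b\psi|\le C/(1+|z|)$, then $b$ is constant.

Put $w=b\psi$ and $\chi=bJ\psi$. The zeros of $\psi$ are isolated and $w$ is bounded, so $2\db w=U\chi$ on $\C$. By \eqref{growth}, $\chi\in L^2(U)$. Let $T$ be the contraction of $L^2(U)$ given by (a), and let $\eta_R$ be a standard cut-off function at radius $R$. Then
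\[
\eta_Rw=T(\eta_R\chi)+\cC(2w\,\db\eta_R),
\]
and the last term is $O(1/R)$ uniformly. So $w=T\chi$. Since $|w|=|\chi|$, the nonnegative form $q$ vanishes at $\chi$. Now \eqref{polar} gives $\partial b=0$.

\medskip\noindent\textbf{Step 3.} Conclusion.

On $\{\psi\ne0\}$ let $W=J\psi/|\psi|^2$. The decomposition $|\psi|^2\partial\psi=\la\partial\psi,\psi\ra\psi+QJ\psi$ and equation \eqref{dirac} give
\[
\db W=-\frac{\bar Q\psi}{|\psi|^4}=0,\qquad\omega(W,\partial W)=\frac h2 .
\]
If $\psi(x_0)\neq0$, Step 2 applies to $b=\omega(W(x_0),W)/(z-x_0)$, because $|W||\psi|=1$. So $\omega(W(x_0),W)$ is an affine function of $z$. The vectors $W(x_0)$ span $\C^2$. Hence $W=p_0+p_1z$ with $\omega(p_0,p_1)=h/2$.

A translation makes $p_0$ orthogonal to $p_1$, and a rescaling makes $|p_0|=|p_1|$. After a rotation in $SU(2)$ we have $W=\sqrt{h/2}\,(-z,1)$, that is, $\psi=\Psi_h$.
\end{proof}

\section{Pohozaev identity and neck analysis}\label{s:neck}

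In this section we estimate the interaction of an isolated bubble with the rest of the solution. For the degree computation we add a linear term to the equation, as in the Brezis--Nirenberg problem \cite{BN}. Our standing assumptions are the following.

\medskip
\noindent\textbf{(A)} The metrics $\gamma_n\in c_n$ converge smoothly to a metric in an admissible class $c$. The functions $H_n$ converge in $C^1$ to $H>0$, and the numbers $s_n\ge0$ are bounded. The pairs $(V_n,\psi_n)$ are nontrivial smooth solutions of \eqref{dirac} with contractive potentials
\[
U_n=H_n|\psi_n|^2+P_n ,
\]
where $P_n$ is $s_n$ times the length element of $\gamma_n$.
\medskip

We pass to subsequences freely, and we often omit the index $n$. Around points $x_n$ we use convergent holomorphic coordinates in which $x_n=0$ and $\gamma_n(0)=|dz|^2$. In these coordinates $|\nabla P|\le CP$, and this remains true after rescaling by a factor $\rho\le1$.

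For a $\C^2$-valued function $\chi$ supported in a coordinate disc, put
\[
\cE_0(\chi)=\|\chi\|_U^2-\re\int\la\cC(UJ\chi),U\chi\ra .
\]
This quantity is invariant under rescaling and under $SU(2)$. The real bilinear form $\re\int\la\cC(J\phi),\phi'\ra$ is symmetric, because $\la Ja,b\ra=\overline{\omega(a,b)}$ and the Cauchy kernel are both antisymmetric.

We may regard $\chi$ as a section of $K^{1/2}\otimes V$ for any $V$, by choosing a parallel frame. Define $\cE_V(\chi)$ in the same way, with $T(J\chi)$ in place of $\cC(UJ\chi)$. Contractivity gives
\begin{equation}\label{pos}
2\cE_V(\chi)\ge\|\chi-T(J\chi)\|_U^2\ge0 .
\end{equation}

The first lemma is a pointwise form of the absorption argument in \cite[Section 5]{LW}.

\begin{lem}\label{decay}
There is $\delta>0$, depending only on $\sup H$, with the following property. Let $\psi$ solve \eqref{dirac} on $\overline B_1$ with $U=H|\psi|^2+P$ and $0\le P\le\delta$. Let $R\ge1$ and $R\ep\le\frac12$. Assume that $|\psi|\le C_1\ep^{-1/2}$ on $B_{R\ep}$ and that $|z||\psi|^2\le\delta$ on $\overline B_1\setminus B_{R\ep}$. Then
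\begin{equation}\label{dec}
|\psi(z)|\le C\Big(\frac{\ep^{1/2}}{\ep+|z|}+1\Big)\quad\text{on }B_1,
\end{equation}
where $C$ depends only on $R$, $C_1$ and $\sup H$.
\end{lem}

\begin{proof}
The estimate is clear for $|z|\le R\ep$ and for $|z|\ge\frac12$. For the remaining $z$, Cauchy's formula gives
\begin{equation}\label{cauchy}
|\psi(z)|\le C+\frac1{2\pi}\int_{B_1}\frac{U|\psi|(y)}{|z-y|}\,dy .
\end{equation}
Put $\mathsf m(z)=\ep^{1/4}(\ep+|z|)^{-3/4}+|z|^{-1/4}$ and $A=\sup_{B_1}|\psi|/\mathsf m$. The disc $B_{R\ep}$ contributes at most $C\ep^{1/2}/(\ep+|z|)\le C\mathsf m(z)$ to the integral. Outside this disc $U\le(\sup H+1)\delta/|y|$, and
\[
\int_\C\frac{|y|^{-1-\alpha}}{|z-y|}\,dy=C_\alpha|z|^{-\alpha}\qquad(0<\alpha<1).
\]
Hence $A\le C+C'\delta A$, where $C'$ depends only on $\sup H$. For small $\delta$ we get $A\le C$, and therefore
\[
U|\psi|\le C\big(\ep^{3/4}(\ep+|y|)^{-9/4}+|y|^{-3/4}\big).
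\]
Inserting this in \eqref{cauchy} gives \eqref{dec}.
\end{proof}

Next we write the Pohozaev identity in the form we need. The symbol $z\cdot\nabla$ denotes the radial derivative $r\partial_r$.

\begin{lem}\label{poho}
Let $\psi$ solve \eqref{dirac} on $B_1$ with $U=H|\psi|^2+P$. Let $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$. Put $\phi=U\psi$, $\pin=\cC(\eta J\phi)$ and $\pout=\psi-\pin$. Then
\begin{equation}\label{pz}
\begin{aligned}
\cE_0(\eta\psi)\le{}&-2\re\int\la z\cdot\nabla\pout,\eta\phi\ra-\frac12\int|\psi|^4\,z\cdot\nabla(\eta H)\\
&-\int|\psi|^2\big(\eta P+z\cdot\nabla(\eta P)\big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Since $\eta^2\le\eta$, we have $\cE_0(\eta\psi)\le\re\int\la\pout,\eta\phi\ra$. Let $X=z\cdot\nabla+\frac12$. Integration by parts gives
\[
\re\int\la X\psi,\eta\phi\ra=-\frac14\int|\psi|^4z\cdot\nabla(\eta H)-\frac12\int|\psi|^2\big(\eta P+z\cdot\nabla(\eta P)\big).
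\]
The quadratic form $\re\int\la\cC(J\phi'),\phi'\ra$ is invariant under $\phi'\mapsto t^{3/2}\phi'(t\,\cdot)$. Differentiating at $t=1$ with $\phi'=\eta\phi$, and using symmetry, we find $\re\int\la X\pin,\eta\phi\ra=0$. So $\psi$ may be replaced by $\pout$ on the left of the last display. This gives \eqref{pz}.
\end{proof}

\begin{defn}
We call $(x_n,\ep_n)$ a \emph{bubbling sequence} if $x_n\to x$, $\ep_n\to0$ and, in suitable parallel frames, $\ep_n^{1/2}\psi_n(\ep_nz)\to\Psi_h$ in $C^1_{\rm loc}(\C)$, where $h=H(x)$.
\end{defn}

Suppose that $x_n$ is a maximum point of $|\psi_n|_{\gamma_n}$ on a disc of radius $\rho_n\le1$ centred at $x_n$, and that $\rho_n|\psi_n(x_n)|^2\to\infty$. Then $x_n$ and $\ep_n=2/(H_n|\psi_n|^2)(x_n)$ form a bubbling sequence. Indeed, the rescaled spinors are bounded, so they converge to a bounded entire solution with a maximum at $0$. The rescaled $P_n$ tend to zero, and the rescaled Szeg\H o kernel of the trivial bundle tends to the Cauchy kernel. So the limit satisfies (a) and (b), and Proposition \ref{bubble} applies.

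We note that
\[
a:=\int_\C h|\Psi_h|^2\Psi_h=2\pi\sqrt{2/h}\,(1,0)\ne0 .
\]
Fix a radial cut-off function $\eta_0$ with $0\le\eta_0\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Fix $\rho_0\le1$ so small that the following hold after any rescaling by a factor at most $\rho_0$: the coordinates cover $B_2$, we have $P\le\delta$ on $B_1$, and the Szeg\H o kernel of the trivial bundle satisfies $|S(z,0)|\ge1/(2|z|)$ on $B_1$.

\begin{prop}\label{neck}
Assume {\rm(A)}. Let $(x_n,\ep_n)$ be a bubbling sequence. Let $\rho_n\le\rho_0$ and $\ep_n/\rho_n\to0$, and suppose that $|z||\psi_n|^2\le C_0$ on $B_{2\rho_n}$. For $M\ge1$ put
\[
\chi_n=\eta_0\Big(\frac{z}{M\sqrt{\ep_n\rho_n}}\Big)\psi_n .
\]
Then the following hold.
\begin{itemize}
\item[(1)] $\rho_n^{1/2}\psi_n(\rho_nz)\to0$ locally uniformly on $\overline B_1\setminus\{0\}$.
\item[(2)] $\limsup(\rho_n/\ep_n)\,\cE_0(\chi_n)\le C/M^2$, with $C$ independent of $M$.
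\item[(3)] $\ep_n^{-1/2}\int|U_n\chi_n|$ is bounded, and $\ep_n^{-1/2}\int U_n\chi_n\to a$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $R\ge1$ with $|z||\Psi_h|^2\le\delta/2$ for $|z|\ge R$. Let $\sigma_n\le\rho_n$ be the largest radius such that $|z||\psi_n|^2\le\delta$ for $R\ep_n\le|z|\le\sigma_n$. Then $\sigma_n/\ep_n\to\infty$. It suffices to prove the proposition with $\sigma_n$ in place of $\rho_n$, because (1) then shows that $\sigma_n=\rho_n$ for large $n$.

Rescale so that $\sigma_n=1$, and write $\ep$ for the rescaled $\ep_n$. Put $r=M\ep^{1/2}$ and $\eta=\eta_0(z/r)$. We use the notation of Lemma \ref{poho}. Constants $C$ do not depend on $M$.

\medskip\noindent\textbf{Step 1.} The limit on the neck.

Lemma \ref{decay} gives \eqref{dec}, and hence
\begin{equation}\label{phi}
|\phi|\le C\Big(\frac{\ep^{3/2}}{(\ep+|z|)^3}+1\Big),\qquad
|\pin|\le C\Big(\frac{\ep^{1/2}}{\ep+|z|}+r\Big)\quad\text{on }B_1 .
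\end{equation}
On $B_{2r}$ these bounds give
\begin{equation}\label{dom}
|\psi|\le C_M\frac{\ep^{1/2}}{\ep+|z|},\qquad|\phi|\le C_M\frac{\ep^{3/2}}{(\ep+|z|)^3}.
\end{equation}
Now (3) follows by dominated convergence.

By the hypothesis on $B_2$ and elliptic estimates, $\psi_n$ converges in $C^1_{\rm loc}(B_2\setminus\{0\})$ to some $\psi_\infty$. By \eqref{phi}, the function $2\db\pout=(1-\eta)J\phi$ is uniformly bounded on $B_1$. So $\pout$ is bounded in $W^{1,8}(B_{1/2})$. Since $\pin\to0$ away from the origin, $\psi_\infty$ extends continuously to $0$, and $\pout\to\psi_\infty$ uniformly on $B_{1/2}$.

\medskip\noindent\textbf{Step 2.} We claim that
\begin{equation}\label{upper}
\limsup\ep^{-1}\cE_0(\eta\psi)\le CM^2\big(M^{-1}+|\psi_\infty(0)|\big)^4 .
\end{equation}

We estimate the terms of \eqref{pz}. By \eqref{dom}, $\||z|\eta\phi\|_{L^{8/7}}\le C_M\ep^{5/4}$. So the first term is $o(\ep)$.

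In the second term, substitute $z=\ep y$. By \eqref{dom}, dominated convergence and the $C^1$ convergence of $H_n$,
\[
\ep^{-1}\int\eta|\psi|^4z\cdot\nabla H\ \longrightarrow\ \int_\C|\Psi_h(y)|^4\,y\cdot\mathbf v\,dy=0
\]
for some constant vector $\mathbf v$. On the annulus $r\le|z|\le2r$, Step 1 gives
\[
|\psi|\le C/M+|\psi_\infty(0)|+o(1).
\]
This annulus has area $3\pi M^2\ep$. So the part of the second term that contains $\nabla\eta$ is at most $\ep$ times the right side of \eqref{upper}, up to $o(\ep)$.

Finally, $|\nabla P|\le CP$ gives
\[
\int|\psi|^2\big(\eta P+z\cdot\nabla(\eta P)\big)\ge P(0)\Big(\frac12\int\eta|\psi|^2-C_M\ep\Big).
\]
Since $\int_\C|\Psi_h|^2=\infty$, Fatou's lemma shows that $\ep^{-1}\int\eta|\psi|^2\to\infty$. So the third term of \eqref{pz} is nonpositive for large $n$. This proves \eqref{upper}.

\medskip\noindent\textbf{Step 3.} We claim that
\begin{equation}\label{lower}
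\int_{B_1}\frac{|\psi_\infty|^2}{|z|^2}\le C\limsup\ep^{-1}\cE_0(\eta\psi).
\end{equation}

Use \eqref{pos} with $V$ trivial. By Lemma \ref{mass} and (3), $\cE_V(\eta\psi)=\cE_0(\eta\psi)+o(\ep)$. Fix $\kappa>0$. On $\kappa\le|z|\le1$ we have $\eta=0$ for large $n$, and
\[
\ep^{-1/2}\,T(\eta J\psi)=\frac1{2\pi}S(z,0)Ja+o(1)
\]
uniformly. The first term on the right has length at least $|a|/(4\pi|z|)$. Since $U\ge H|\psi|^2$, we obtain \eqref{lower} by letting first $n\to\infty$ and then $\kappa\to0$.

\medskip\noindent\textbf{Step 4.} Conclusion.

Take $M=1$ in \eqref{upper} and \eqref{lower}. The integral in \eqref{lower} is finite, so $\psi_\infty(0)=0$. Now \eqref{upper} becomes (2). Letting $M\to\infty$ in \eqref{lower} gives $\psi_\infty=0$ on $B_1$, which is (1).
\end{proof}

\section{A priori estimate and existence}\label{s:proofs}

In this section we first exclude blow-up, and then prove the results stated in the introduction. Lengths of spinors and distances refer to $\gamma_n$.

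\begin{thm}\label{apriori}
Under assumption {\rm(A)}, the sequence $\max_\Sigma|\psi_n|$ is bounded.
\end{thm}

\begin{proof}
Suppose that $\max|\psi_n|\to\infty$, and put $\Lambda=3/\min H$. Let $d_n$ be the smallest distance between two points $x,y$ with
\begin{equation}\label{pair}
\dist(x,y)\min\{|\psi_n(x)|^2,|\psi_n(y)|^2\}\ge\Lambda ,
\end{equation}
and let $d_n=1$ if there are no such points. There are two cases.

\medskip\noindent\textbf{Case 1:} $d_n$ is bounded away from zero.

Let $x_n\to x$ be maximum points of $|\psi_n|$. They define a bubbling sequence, and $|\psi_n(y)|^2\dist(y,x_n)\le\Lambda$ whenever $\dist(y,x_n)<d_n$. So Proposition \ref{neck} applies with a fixed radius $\rho_n=\rho$.

Let $V$ and $m$ be given by Lemma \ref{mass} at $x$. For $A\in SU(2)$ write $Aa=(b_1,b_2)$. Then
\[
\la\diag(m,-m)JAa,Aa\ra=-2m\bar b_1\bar b_2 ,
\]
and we choose $A$ so that this equals $|m||a|^2$. By \eqref{pos} and parts (2) and (3) of Proposition \ref{neck},
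\[
0\le\limsup\ep_n^{-1}\cE_V(A\chi_n)\le\frac{C}{\rho M^2}-\frac{|m||a|^2}{2\pi}.
\]
This is false for large $M$.

\medskip\noindent\textbf{Case 2:} $d_n\to0$.

Take a pair that realizes $d_n$. Centre the coordinate at one of its points, and rescale by $d_n$. The two points converge to $p_1=0$ and $p_2$, with $|p_2|=1$. By the minimality of $d_n$, on any compact set and for large $n$,
\begin{equation}\label{short}
|x-y|\min\{|\psi_n(x)|^2,|\psi_n(y)|^2\}\le2\Lambda\qquad\text{if }|x-y|\le\tfrac12 .
\end{equation}

Suppose first that the rescaled $\psi_n$ are locally bounded on $\C$. Then they converge to an entire solution, which satisfies \eqref{pair} at $p_1,p_2$. By Proposition \ref{bubble}, it is a bubble with $h\geq\min H$. A bubble centred at $z_0$ satisfies $|\psi|^2\le1/(h|z-z_0|)$. So the left side of \eqref{pair} is at most $2/h<\Lambda$, a contradiction.

Hence the set $Z$ of blow-up points of the rescaled sequence is not empty. By \eqref{short} and a diagonal argument, we may assume that $Z$ is discrete, that the whole sequence blows up at each point of $Z$, and that it converges in $C^1_{\rm loc}(\C\setminus Z)$.

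Let $p\in Z$, and let $x_n$ be a maximum point of $|\psi_n|$ on $\overline B_{1/4}(p)$. By \eqref{short}, $x_n\to p$, and $|z-x_n||\psi_n|^2$ is bounded on this disc. So $x_n$ defines a bubbling sequence, and Proposition \ref{neck} applies with rescaled radius $\frac1{16}$. By part (1), the limit on $\C\setminus Z$ vanishes near $p$. By unique continuation it vanishes identically. In view of \eqref{pair}, both $p_1$ and $p_2$ belong to $Z$.

Let $\ep_{i,n}$, $\chi_{i,n}$ and $a_i$ be the rescaled data given by Proposition \ref{neck} at $p_i$, written in one parallel frame. Choose $A\in SU(2)$ such that
\[
\frac{\la Ja_1,Aa_2\ra}{p_2-p_1}=|a_1||a_2| .
\]
Apply \eqref{pos}, with $V$ trivial, to
\[
\chi=\ep_{1,n}^{-1/2}\chi_{1,n}+\ep_{2,n}^{-1/2}A\chi_{2,n}.
\]
The two summands have disjoint supports, which shrink to $p_1$ and $p_2$. The regular part of the rescaled Szeg\H o kernel tends to zero. So parts (2) and (3) give
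\[
0\le\limsup\cE_V(\chi)\le\frac C{M^2}-\frac{|a_1||a_2|}{\pi}.
\]
This is again false for large $M$.
\end{proof}

\begin{cor}\label{limit}
Assume {\rm(A)}, and suppose that $H_n\to H$ smoothly. Then a subsequence of $(V_n,\psi_n/\max|\psi_n|)$ converges smoothly to a pair $(V,\hat\psi)$, where $\hat\psi$ has no zeros. If all $s_n$ are zero, then $\max|\psi_n|$ converges to a positive number along this subsequence.
\end{cor}

\begin{proof}
By Theorem \ref{apriori}, we may assume that $\max|\psi_n|^2\to t<\infty$ and $s_n\to s$. By bootstrapping, the normalized spinors converge smoothly. The limit $\hat\psi\not\equiv0$ solves \eqref{dirac} with the contractive potential $tH|\hat\psi|^2+s$. Since $\db$ is injective, $t$ and $s$ are not both zero. So Lemma \ref{zeros} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
By Lemma \ref{HM}, the boundary spinors of $g_n$ satisfy (A) with $s_n=0$. By Corollary \ref{limit}, they subconverge smoothly to a spinor without zeros. The two fundamental forms of the boundary are determined by the spinor and its first derivatives, so they converge as well. The theorem follows from Lemma \ref{fill}.
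\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Fix a metric $\gamma_0\in c$ and use it to identify potentials with functions. Let $\mathcal X$ be the space of functions in $C^{5,1/2}(\Sigma)$ with mean zero, and put $s_*=\lambda(1)$.

\medskip\noindent\textbf{Step 1.} The homotopy.

Let $s\in[0,s_*]$ and $v\in\mathcal X$. The function $\lambda$ is continuous, strictly decreasing and homogeneous of degree $-1$. So there is a unique $t=t(s,v)\ge0$ such that
\[
U=tHe^v+s\qquad\text{satisfies}\qquad\lambda(U)=1 .
\]
The number $t$ depends continuously on $(s,v)$, and it vanishes exactly when $s=s_*$. Let $\psi$ be a ground state for $U$, and let $\Phi_s(v)$ be $\log|\psi|^2$ minus its mean. By Proposition \ref{ground}, $\Phi_s(v)$ is well defined.

We have $\min U\le s_*\le\max U$. So if $v$ ranges over a bounded set, then $U$ is bounded in $C^{5,1/2}$ and bounded away from zero. The normalized ground states are then bounded in $C^{6,1/2}$. They are also bounded away from zero, since their limits are ground states. Together with uniqueness, this shows that $\Phi:[0,s_*]\times\mathcal X\to\mathcal X$ is continuous and compact. The map $\Phi_{s_*}$ is constant.

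\medskip\noindent\textbf{Step 2.} The fixed points are bounded, uniformly in $s$.

Let $v=\Phi_s(v)$ with $s<s_*$, and scale the ground state so that $|\psi|^2=te^v$. Then $\psi$ solves \eqref{dirac} with $U=H|\psi|^2+s$. It is smooth by bootstrapping, and $U$ is contractive by Proposition \ref{ground}. So every sequence of such fixed points satisfies (A). By Corollary \ref{limit}, it is bounded in $\mathcal X$. On a large ball we therefore have
\[
\deg(I-\Phi_0)=\deg(I-\Phi_{s_*})=1 .
\]

\medskip\noindent\textbf{Step 3.} The fixed points of $\Phi_0$.

Let $v$ be a fixed point of $\Phi_0$, with $\psi$ as in Step 2. By Proposition \ref{ground}, $\psi$ is a multiple of the boundary spinor of a flat metric on $N$. Scale this metric so that it induces $|\psi|^4\gamma_0$ on $\Sigma$. Its mean curvature is then $U/|\psi|^2=H$, so it solves \eqref{bvp}. Since $\psi$ is smooth, the metric can be taken smooth.

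Conversely, let $g$ solve \eqref{bvp}. By Lemma \ref{HM}, its boundary spinor $\psi$ is a ground state for $H|\psi|^2$, with $\lambda=1$. So $\log|\psi|^2$ minus its mean is a fixed point $v$ of $\Phi_0$. The boundary metric is recovered from $v$ as $t(0,v)^2e^{2v}\gamma_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Theorem \ref{thm2} shows that (1) implies (3). Clearly (3) implies (2), and (2) implies (1).

For the last assertion, divide the solid cylinder of radius $1$ by the screw motion with angle $\alpha$ and translation $\beta>0$. The quotient is a flat solid torus with mean convex boundary
\[
\C/\big(2\pi\mathbb Z+(\alpha+i\beta)\mathbb Z\big),
\]
whose meridian corresponds to $2\pi$. Every conformal torus with a chosen meridian has this form. A diffeomorphism of the boundary that preserves the meridian class extends over the solid torus. So every $c$ is admissible.
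\end{proof}

\end{document}
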